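\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\K}{\mathrm K}
\newcommand{\Cst}{\mathrm C^*}
\newcommand{\Fin}{\mathcal K}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\End}{End}

\begin{document}
\title{Oriented cycles and Morita equivalence of Leavitt path algebras}
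\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that there are finite graphs with isomorphic
  \(\Cst\)-algebras whose Leavitt path algebras are not Morita
  equivalent over any field.  These Leavitt path algebras have the
  same ordered, filtered algebraic \(\K\)-theory and the same filtered
  Hochschild and cyclic homology.  So the \(\K\)-theoretic
  classification of unital graph \(\Cst\)-algebras does not carry over
  to Leavitt path algebras.  The missing invariant is the direction of
  a cycle, which we recover from an inductive limit.  We also prove
  that essential finite graphs with Morita equivalent Leavitt path
  algebras are flow equivalent up to Cuntz splices.
\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

Let \(k\) be a field and let \(E=(E^0,E^1,s,r)\) be a finite directed
graph.  We assume that \(E\) is \emph{essential}, that is, each vertex
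emits and receives an edge.  The \emph{Leavitt path algebra} \(L(E)\)
is the \(k\)-algebra generated by orthogonal idempotents \(v\in E^0\)
and by elements \(e=s(e)\,e\,r(e)\) and \(e^*=r(e)\,e^*s(e)\) for
\(e\in E^1\), subject to
\[
e^*f=\delta_{e,f}\,r(e),\qquad \sum_{s(e)=v} ee^*=v.
\]
For \(k=\C\), its enveloping \(\Cst\)-algebra is the graph
\(\Cst\)-algebra \(\Cst(E)\).

Eilers, Restorff, Ruiz and S\o rensen~\cite{ERRS:Complete} classify
unital graph \(\Cst\)-algebras by ordered, filtered \(\K\)-theory.
This invariant consists of the \(\K\)-groups of the gauge-invariant
subquotients and the exact sequences between them.  It is a central
problem about Leavitt path algebras whether they admit such a
classification; see the survey~\cite{Cortinas-Hazrat}.  A second
problem compares the two kinds of algebras directly.  Abrams and
Tomforde~\cite{Abrams-Tomforde} conjectured that isomorphism or Morita
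equivalence of complex Leavitt path algebras passes to the graph
\(\Cst\)-algebras, and this is proved for unital algebras
in~\cite{ERRS:Complete}.  Does the converse hold for finite graphs?

We shall answer both questions in the negative.  The graphs with
adjacency matrices
\begin{equation}
  \label{eq:pair}
  \begin{pmatrix}1&1&2\\0&2&1\\0&0&1\end{pmatrix}
  \qquad\text{and}\qquad
  \begin{pmatrix}1&1&0\\0&2&1\\0&0&1\end{pmatrix}
\end{equation}
have isomorphic \(\Cst\)-algebras.  Their Leavitt path algebras are
not Morita equivalent, whatever the field.  Yet they have the same
ordered, filtered algebraic \(\K\)-theory in all degrees.  Hochschild
and cyclic homology do not separate them either, nor does any other
Morita invariant theory with excision.  Here and throughout, Morita
equivalence means Morita equivalence of rings.  It need not respect
the scalars, the grading, the involution or the diagonal subalgebra.

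Our construction resembles one of Albandik and
Meyer~\cite{Albandik-Meyer}.  They read Cuntz--Pimsner covariance as
nondegeneracy, and they impose it by an inductive limit over an Ore
monoid~\(P\).  This turns an action of~\(P\) into an action of its
group completion~\(G\).  We consider \(P=\N\) and a loop~\(x\)
that is a strongly connected component of~\(E\) by itself.  If the
loop has an exit, then it acts degenerately on the projective module
at its vertex.  The quotient on which it becomes nondegenerate is the
inductive limit along~\(x^*\).  Our main observation is that this
limit, viewed as a module over the ambient ring, still knows which
half of~\(\Z\) was used to build it.  Hence a Morita equivalence
cannot exchange \(x\) and~\(x^{-1}\).  So it preserves the index
of~\(x\), including its sign.  The indices for the two graphs
in~\eqref{eq:pair} are \(+1\) and~\(-1\).

The same invariant gives a general classification result.  Flow
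equivalent graphs are known to have Morita equivalent Leavitt path
algebras.  We prove the converse up to Cuntz splices, for all
essential finite graphs and all fields (Theorem~\ref{the:flow}).

We do not decide, however, whether the Cuntz splice preserves Morita
equivalence.  For simple algebras, this is the algebraic
Kirchberg--Phillips question.  Our counterexamples are not simple;
they have finitely many graded ideals, but infinitely many ideals.

\section{Contracting automorphisms}
\label{sec:contracting}

We first describe the invariant for an arbitrary unital ring~\(R\).
Modules are right modules, and endomorphisms act on the left.

\begin{definition}
  \label{def:contracting}
  An automorphism~\(a\) of an \(R\)-module~\(M\) is
  \emph{contracting} if there are a finitely generated projective
  module~\(Q\), a surjection \(\pi\colon Q\to M\) and
  \(f\in\End(Q)\) such that
  \[
  \pi f=a\pi,\qquad \ker\pi=\bigcup_{n\in\N}\ker f^n.
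  \]
\end{definition}

The inclusion \(\ker f^n\subseteq\ker\pi\) follows from
\(\pi f=a\pi\).  So the second condition says that \(f\) is locally
nilpotent on \(\ker\pi\).  Equivalently, the maps \(a^{-n}\pi\) induce
an isomorphism
\[
\Z[\Z]\otimes_{\Z[\N]}Q
=\varinjlim\bigl(Q\xrightarrow{f}Q\xrightarrow{f}Q\to\dotsb\bigr)
\xrightarrow{\ \cong\ }M.
\]
This is the base change from an Ore monoid to its group completion
that computes the \(\K\)-theory of the unit fibre of a Cuntz--Pimsner
algebra in~\cite{Albandik-Meyer}.  Definition~\ref{def:contracting}
uses only categorical notions.  Hence equivalences of module
categories preserve contracting automorphisms.

\begin{proposition}
  \label{pro:one_direction}
  Let \(a\) be an automorphism of~\(M\).  If both \(a\) and~\(a^{-1}\)
  are contracting, then \(M\) is projective.
\end{proposition}

\begin{proof}
  Choose \((Q,\pi,f)\) for~\(a\) and \((Q',\pi',g)\) for~\(a^{-1}\).
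  Since \(Q\) is projective, there is \(\alpha\colon Q\to Q'\) with
  \(\pi'\alpha=\pi\).  Then \(\pi'g\alpha f=a^{-1}\pi f=\pi\).  So
  \(\alpha-g\alpha f\) maps~\(Q\) into \(\ker\pi'\).  Since \(Q\) is
  finitely generated, there is \(l\in\N\) with
  \(g^l(\alpha-g\alpha f)=0\).  Thus \(\beta=g^l\alpha\) satisfies
  \(\beta=g\beta f\), and hence
  \[
  \beta=g^n\beta f^n\qquad\text{for all }n\in\N.
  \]
  It follows that \(\beta\) vanishes on
  \(\bigcup\ker f^n=\ker\pi\).  So \(\beta=\sigma\pi\) for a
  homomorphism \(\sigma\colon M\to Q'\).  Now
  \(\pi'\sigma\pi=\pi'g^l\alpha=a^{-l}\pi\) gives
  \(\pi'\sigma=a^{-l}\).  Thus \(\sigma a^l\) is a section
  for~\(\pi'\).
\end{proof}

This is a module-theoretic relative of two known criteria.  The kernel
of a homomorphism from a finitely generated group onto~\(\Z\) is
finitely generated if both directions belong to the
Bieri--Neumann--Strebel invariant~\cite{BNS}.  And a finite free
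complex over a Laurent polynomial ring is finitely dominated over the
coefficient ring if both its Novikov homologies vanish~\cite{Ranicki}.

\section{Morita equivalences of Leavitt path algebras}
\label{sec:Morita}

We call a finite graph \emph{looped} if there is a loop at each
vertex.  Let \(E\) be essential and let \(v\) be a vertex without a
loop.  We may \emph{collapse}~\(v\), that is, delete it and replace
each path of length~\(2\) through~\(v\) by an edge.  The new graph is
essential.  It is flow equivalent to~\(E\) because its edge shift is a
cross section for the suspension flow of the edge shift of~\(E\).  Its
Leavitt path algebra is the full corner \((1-v)L(E)(1-v)\), so the
Morita equivalence class does not change either
(compare~\cite{Clark-Sims}).  Finitely many such steps give a looped
graph.  Therefore, we only consider looped graphs in this section.

\subsection{Ideals and \texorpdfstring{\(\K\)}{K}-theory}
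\label{sec:ideals}

Let \(\mathcal P\) be the set of strongly connected components
of~\(E\), with \(j\le i\) if there is a path from~\(i\) to~\(j\).  A
component is \emph{cyclic} if it consists of one vertex and one loop.
For a set~\(H\) of components, let \(E_H\) be the full subgraph on
their vertices and let \(p_H\in L(E)\) be the sum of these vertices.
We call~\(H\) \emph{hereditary} if \(j\le i\in H\) implies \(j\in H\).
The subscripts \({\le}i\) and \({<}i\) stand for the hereditary sets
\(\{j\mid j\le i\}\) and \(\{j\mid j<i\}\).  Define
\[
d\colon \Z^{E^0}\to\Z^{E^0},\qquad d(v)=v-\sum_{s(e)=v}r(e),
\]
and let \(d_H\) and~\(d_i\) be the same maps for the graphs \(E_H\)
and~\(E_i\).  If \(H\) is hereditary, then \(d_H\) is a restriction
of~\(d\).  If \(\xi\in\ker d_i\), then \(d(\xi)\) is supported
in~\(E_{<i}^0\).  This defines a map
\[
\delta_i\colon \ker d_i\to\coker d_{<i},\qquad \xi\mapsto[d(\xi)].
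\]

We shall use the following known facts about a looped graph~\(E\).
\begin{enumerate}[label=\textup{(L\arabic*)}]
\item\label{L1} Each finitely generated projective \(L(E)\)-module is
  isomorphic to a finite direct sum of modules \(vL(E)\), and
  \(v\mapsto[vL(E)]\) induces an isomorphism
  \(\coker d\cong\K_0(L(E))\); see~\cite{AMP}.
\item\label{L2} Let \(H\) be hereditary.  Then
  \(p_HL(E)p_H=L(E_H)\).  The ideal~\(I_H\) generated by~\(p_H\) has
  local units and is spanned by the monomials \(\mu\nu^*\) for paths
  \(\mu,\nu\) with common range in~\(E_H\).  The quotient
  \(L(E)/I_H\) is \(L(E_{\mathcal P\setminus H})\).  The map
  \(H\mapsto I_H\) is a lattice isomorphism onto the graded ideals;
  see \cite[Chapter~2]{AAS}.  Saturation is automatic because of the
  loops.
\item\label{L3} If \(i\) is cyclic with loop~\(x\), then
  \(L(E_i)=k[x^{\pm1}]\).  Otherwise, \(L(E_i)\) is simple with
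  centre~\(k\); see \cite{AAS,ArandaPino-Crow}.
\item\label{L4} The cokernel of the map
  \(\K_1(k^{E^0})\to\K_1(L(E))\) induced by the inclusion of the
  vertices is isomorphic to \(\ker d\); see~\cite{ABC}.
\item\label{L5} The \emph{Cohn algebra} of~\(E\) is defined like
  \(L(E)\), but without the relations \(\sum ee^*=v\).  The kernel of
  its projection to \(L(E)\) is a direct sum of infinite matrix
  algebras over~\(k\), one for each vertex~\(v\), with minimal
  idempotents \(q_v=v-\sum_{s(e)=v}ee^*\); see
  \cite[Section~1.5]{AAS}.
\end{enumerate}

Let \(R\) be a unital ring and \(I=RpR\) an ideal with local units that
is generated by an idempotent~\(p\).  There is an index map
\[
\partial\colon \K_1(R/I)\to\K_0(I)\cong\K_0(pRp).
\]
It is natural for morphisms of extensions.  It is also natural for
Morita equivalences because it is the boundary map for the functor
\(Q\mapsto Q/QI\) on finitely generated projective modules
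(see \cite[Chapter~VII]{Bass}).  We choose its sign so that an
automorphism of \(Q/QI\) with a left invertible lift
\(f\in\End(Q)\) has index \([\coker f]\).

Now let \(E\) and~\(E'\) be looped graphs and let \(\Phi\) be an
equivalence between the module categories of \(L(E)\) and~\(L(E')\).
We put primes on the objects that belong to~\(E'\).  The
equivalence~\(\Phi\) induces an isomorphism between the ideal
lattices, which preserves trace ideals of finitely generated
projective modules.  By~\ref{L1}, these trace ideals are exactly the
ideals~\(I_H\).  So the lattices of hereditary sets are isomorphic.
Their join-irreducible elements are the sets \(\{j\mid j\le i\}\).
Hence we get an order isomorphism \(\mathcal P\cong\mathcal P'\),
which we use to identify these two sets.

A finitely generated projective module~\(Q\) satisfies \(QI_H=Q\) if
and only if it is a summand of \((p_HL(E))^n\) for some~\(n\).  The
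category of such modules is equivalent to the category of finitely
generated projective \(L(E_H)\)-modules.  Thus \(\Phi\) induces Morita
equivalences~\(\Phi_H\) between \(L(E_H)\) and~\(L(E'_H)\).  These give
isomorphisms
\[
\kappa_H\colon \coker d_H\to\coker d'_H,
\]
which commute with the maps induced by inclusions of hereditary sets.
The equivalence~\(\Phi_{\le i}\) matches the ideals generated by
\(p_{<i}\) and~\(p'_{<i}\).  So it descends to a Morita
equivalence~\(\Phi_i\) between \(L(E_i)\) and~\(L(E'_i)\).  On~\(\K_0\),
this gives the map \(\kappa_i\colon\coker d_i\to\coker d'_i\) induced
by~\(\kappa_{\le i}\).  By~\ref{L3}, a component is cyclic in~\(E\) if
and only if it is cyclic in~\(E'\).

\subsection{The index of a cycle}
\label{sec:index}

\begin{definition}
  Let \(i\) be a cyclic component with vertex~\(v\) and loop~\(x\).
  Its \emph{exits} are the edges \(e\ne x\) with \(s(e)=v\).  Its
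  \emph{index} is
  \[
  \ind(i)=\sum_{\text{exits }e}[r(e)]=-\delta_i(v)\in\coker d_{<i}.
  \]
\end{definition}

Fix such a component.  Let \(R=L(E_{\le i})\) and \(I=Rp_{<i}R\), and
let
\[
M=R/I=vR/vI.
\]
The endomorphism ring of the \(R\)-module~\(M\) is \(k[x^{\pm1}]\).
Left multiplication by~\(x\) on~\(vR\) has the left inverse~\(x^*\),
and its cokernel is the sum of the modules \(ee^*R\cong r(e)R\) for
the exits~\(e\).  The same holds for non-zero multiples of~\(x\), with
a multiple of~\(x^*\) as left inverse.  Thus
\begin{equation}
  \label{eq:index}
  \partial[cx]=\ind(i)\qquad\text{for all }c\in k^\times.
\end{equation}

\begin{lemma}
  \label{lem:loop}
  The automorphisms \(cx^{-1}\) of~\(M\) for \(c\in k^\times\) are
  contracting.  If \(i\) has an exit, then \(M\) is not a projective
  \(R\)-module.
\end{lemma}

\begin{proof}
  Let \(Q=vR\) and let \(f\) be left multiplication by~\(cx^*\).  This
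  lifts~\(cx^{-1}\).  By~\ref{L2}, the kernel~\(vI\) of \(Q\to M\) is
  spanned by elements \(x^ney\) with \(n\in\N\), an exit~\(e\) and
  \(y\in R\).  Such an element is killed by~\(f^{n+1}\) because
  \(x^*e=0\).  So \(cx^{-1}\) is contracting.

  If \(M\) is projective, then \(vI\) is a direct summand of~\(Q\) and
  hence finitely generated.  Then \(f^n(vI)=0\) for some~\(n\).  An
  exit~\(e\) would give \(x^ne\in vI\) with
  \(f^n(x^ne)=c^ne\ne0\).
\end{proof}

\begin{theorem}
  \label{the:index}
  Let \(\Phi\) be a Morita equivalence between the Leavitt path
  algebras of two looped graphs \(E\) and~\(E'\).  Let \(i\) be a
  cyclic component, with vertices \(v\) in~\(E\) and \(v'\) in~\(E'\).
  Then
  \[
  \kappa_i[v]=[v'],\qquad \kappa_{<i}(\ind(i))=\ind'(i).
  \]
\end{theorem}

\begin{proof}
  The equivalence~\(\Phi_{\le i}\) maps~\(M\) to a finitely generated
  projective module over \(R'/I'=k[x'^{\pm1}]\).  This module is free,
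  and it has rank~\(1\) because it is indecomposable.  So we may
  identify it with~\(M'\).  This proves the first equation and gives a
  ring isomorphism
  \[
  \psi\colon k[x^{\pm1}]=\End(M)\to\End(M')=k[x'^{\pm1}].
  \]
  A Laurent polynomial~\(y\) is constant if and only if each of \(y\)
  and~\(1+y\) is zero or invertible.  Hence \(\psi(k)=k\).  The units
  modulo~\(k^\times\) form an infinite cyclic group.  So
  \(\psi(x)=cx'\) or \(\psi(x)=cx'^{-1}\) for some \(c\in k^\times\).

  If \(i\) is minimal in~\(\mathcal P\), then \(\coker d_{<i}=0\) and
  there is nothing more to prove.  Otherwise, \(i\) has an exit in
  both graphs.  Lemma~\ref{lem:loop} shows that \(x^{-1}\) is
  contracting.  Hence so is \(\psi(x)^{-1}\).  If
  \(\psi(x)=cx'^{-1}\), then \(\psi(x)\) is contracting as well.  Then
  \(M'\) is projective over~\(R'\) by
  Proposition~\ref{pro:one_direction}, which contradicts
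  Lemma~\ref{lem:loop}.  Thus \(\psi(x)=cx'\).
  Now~\eqref{eq:index} and the naturality of~\(\partial\) give
  \[
  \kappa_{<i}(\ind(i))=\kappa_{<i}(\partial[x])=\partial[cx']
  =\ind'(i).\qedhere
  \]
\end{proof}

Without Proposition~\ref{pro:one_direction}, this argument only shows
that the index is preserved up to a sign.  In many graphs, the order
on~\(\K_0\) determines this sign.  The next section deals with graphs
where it does not.

\section{Graphs with the same \texorpdfstring{\(\Cst\)}{C*}-algebra}
\label{sec:examples}

Let \(F\) be the graph with two vertices \(w\) and~\(z\), two loops
at~\(w\), one edge from~\(w\) to~\(z\), and one loop at~\(z\).  Let
\(B=L(F)\).  Then \(\K_0(B)=\Z\cdot[z]\) and \([w]=-[z]\).  Left
multiplication by the three edges with source~\(w\) is an isomorphism
\(wB\oplus wB\oplus zB\cong wB\).  Adding~\(zB\) on both sides gives
\begin{equation}
  \label{eq:BB}
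  B\oplus B\cong B.
\end{equation}

Let \(m=(m_1,\dotsc,m_n)\) be a tuple of non-zero integers.  We build a
looped graph \(E(m)\) by adding vertices \(u_1,\dotsc,u_n\) to~\(F\).
Each~\(u_j\) carries one loop~\(x_j\).  If \(m_j>0\), then \(u_j\) also
emits one edge to~\(w\) and \(m_j+1\) edges to~\(z\).  If \(m_j<0\),
then it emits \(-m_j\) edges to~\(w\) instead.  So \(\{u_j\}\) is a
cyclic component with index \(m_j[z]\).  The matrices
in~\eqref{eq:pair} describe \(E(1)\) and~\(E(-1)\).

\begin{theorem}
  \label{the:distinct}
  Let \(k\) be any field.  The rings \(L(E(m))\) and \(L(E(m'))\) are
  Morita equivalent if and only if \(m'\) is a permutation of~\(m\).
\end{theorem}

\begin{proof}
  Permuting~\(m\) gives an isomorphic graph.  Conversely, take a
  Morita equivalence.  The components are ordered by \(z<w<u_j\).  So
  the induced order isomorphism fixes \(z\) and~\(w\) and permutes
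  the~\(u_j\).  The first equation in Theorem~\ref{the:index} gives
  \(\kappa_{\le z}[z]=[z]\).  Hence \(\kappa_{\le w}\) is the identity
  map on \(\K_0(B)=\Z\cdot[z]\).  The second equation in
  Theorem~\ref{the:index} now says that corresponding entries of \(m\)
  and~\(m'\) are equal.
\end{proof}

We are going to show that the usual invariants do not see the signs of
the entries.  We may change one sign at a time.  So we let
\(m'=(-m_1,m_2,\dotsc,m_n)\), \(L=L(E(m))\) and \(L'=L(E(m'))\) in the
following construction.

Let \(p=w+z\), so that \(pLp=B\).  The right \(B\)-module \(X=Lp\) is
the direct sum of the modules \(\mu B\cong r(\mu)B\), where \(\mu\)
runs through \(w\), \(z\) and the paths \(x_j^le\) with \(l\in\N\) and
an exit~\(e\) of~\(\{u_j\}\).  Thus
\[
X=B\oplus\bigoplus_{j=1}^n N_j^{(\N)},\qquad
N_j=\bigoplus_{\text{exits }e\text{ of }\{u_j\}} r(e)B.
\]
The algebra~\(L\) acts on~\(X\) by left multiplication.  Here \(x_j\)
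and~\(x_j^*\) act on~\(N_j^{(\N)}\) by the forward shift~\(S\) and the
backward shift~\(S^*\), and they vanish on the other summands.  The
ideal \(LpL\) is the direct sum of the spaces \(\mu B\nu^*\) with
\(\mu,\nu\) as above.  So it is identified with the algebra
\(\Fin(X)\) of matrices with finitely many non-zero entries.  All
operators below have finitely many non-zero entries in each row and
column, and the finite matrices form an ideal among these.  We
write~\(\equiv\) for equality modulo this ideal.  No non-zero Laurent
polynomial in a shift is a finite matrix.  Hence
\(L/LpL=\bigoplus_j k[x_j^{\pm1}]\) acts faithfully
modulo~\(\Fin(X)\).

Let \(N=N_1\) and let \(N'\) be the corresponding module for~\(m'\).
Write \(X=X_0\oplus N^{(\N)}\) and \(X'=X_0\oplus N'^{(\N)}\).  Let
\[
Y=X_0\oplus Y_1\oplus Y_2\oplus Y_3,\qquad
Y_1=Y_3=N^{(\N)},\qquad Y_2=N'^{(\N)},
\]
and define two operators on \(Y_1\oplus Y_2\oplus Y_3\) by
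\[
T=S\oplus S^*\oplus S^*,\qquad T^*=S^*\oplus S\oplus S.
\]

\begin{lemma}
  \label{lem:shifts}
  There are invertible operators \(W\) on \(Y_2\oplus Y_3\) and \(W'\)
  on \(Y_1\oplus Y_3\) with
  \begin{alignat*}{2}
    S|_{Y_1}\oplus W&\equiv T,&\qquad
    S^*|_{Y_1}\oplus W^{-1}&\equiv T^*,\\
    S|_{Y_2}\oplus W'&\equiv T^*,&\qquad
    S^*|_{Y_2}\oplus W'^{-1}&\equiv T.
  \end{alignat*}
  If \(k=\C\), then they may be chosen unitary.
\end{lemma}

\begin{proof}
  The module \(Z=N\oplus N'\) is the sum of \(\lvert m_1\rvert+1\)
  copies of \(wB\oplus zB=B\).  So~\eqref{eq:BB} gives an isomorphism
  \(\theta\colon Z\oplus Z\to Z\), which is unitary if \(k=\C\).
  On \(Y_2\oplus Y_3=Z^{(\N)}\), let
  \[
  W(\xi_0,\xi_1,\xi_2,\dotsc)=(\theta(\xi_0,\xi_1),\xi_2,\xi_3,\dotsc).
  \]
  Then \(W\equiv S^*\) and \(W^{-1}\equiv S\).  Identify
  \(Y_1\oplus Y_3\) with~\(N^{(\Z)}\), putting~\(Y_1\) in the degrees
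  \(-1,-2,\dotsc\) and \(Y_3\) in the degrees \(0,1,\dotsc\).  The
  bilateral shift will do for~\(W'\).
\end{proof}

\subsection{Filtered homology}
\label{sec:homology}

\begin{definition}
  A \emph{homology theory} is a functor~\(h_*\) from \(k\)-algebras
  with local units to \(\Z\)-graded Abelian groups with the following
  properties.  It has natural long exact sequences for extensions of
  such algebras.  And the inclusion \(qAq\to A\) induces an
  isomorphism if \(q\) is an idempotent with \(AqA=A\).

  The \emph{filtered \(h\)-homology} of \(L(E)\) for a looped
  graph~\(E\) consists of the groups \(h_*(I_H/I_G)\) for hereditary
  sets \(G\subseteq H\), together with the maps between them that
  occur in the long exact sequences for nested triples of hereditary
  sets.
\end{definition}

Nonconnective algebraic \(\K\)-theory, Hochschild homology and cyclic
homology are homology theories in this sense; excision for them is
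proved in \cite{Suslin-Wodzicki,Wodzicki}.

\begin{theorem}
  \label{the:homology}
  Let \(\lvert m_j\rvert=\lvert m'_j\rvert\) for all~\(j\).  Then
  \(L(E(m))\) and \(L(E(m'))\) have isomorphic filtered \(h\)-homology
  for every homology theory~\(h_*\).  For algebraic \(\K\)-theory, the
  isomorphism preserves the positive cones of all \(\K_0\)-groups and
  the class of the unit.
\end{theorem}

\begin{proof}
  We may assume that \(m\) and~\(m'\) are as in the construction
  above.  Let \(\chi\colon L\to k[x_1^{\pm1}]\) be the quotient map
  that kills all vertices except~\(u_1\), and define~\(\chi'\)
  similarly.  Let \(L\) and~\(L'\) act on~\(Y\) by
  \[
  \varphi(a)=a|_{X_0\oplus Y_1}\oplus\chi(a)(W),\qquad
  \varphi'(a)=a|_{X_0\oplus Y_2}\oplus\chi'(a)(W').
  \]
  These unital homomorphisms agree on~\(B\), on all vertices, and on
  \(x_j\) and~\(x_j^*\) for \(j\ge2\).  They map \(LpL\) and \(L'pL'\)
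  into~\(\Fin(Y)\).  Lemma~\ref{lem:shifts} gives
  \(\varphi(x_1)\equiv\varphi'(x_1^*)\) and
  \(\varphi(x_1^*)\equiv\varphi'(x_1)\).  So we may define a unital
  algebra
  \[
  A=\varphi(L)+\Fin(Y)=\varphi'(L')+\Fin(Y),
  \]
  and \(\varphi\) and~\(\varphi'\) induce isomorphisms
  \begin{equation}
    \label{eq:quotients}
    L/LpL\cong A/\Fin(Y)\cong L'/L'pL'.
  \end{equation}

  We view the vertices as elements of~\(A\).  Then \(p\) is the
  projection onto the summand \(B\subseteq X_0\), and \(pAp=B\).  Let
  \(A_H=Ap_HA\) for a hereditary set~\(H\).  Since \(Y\) is a s of
  copies of \(wB\) and~\(zB\), we have \(A_{\le w}=\Fin(Y)\).  The
  ideal~\(A_{\le z}\) consists of the finite matrices with entries in
  \(BzB\).  If \(w\in H\), then \(A_H=\varphi(I_H)+\Fin(Y)\).  All
  these ideals have local units.  For \(w\in H\), we take the sum of
  the \(u_j\in H\) and of the projections onto finitely many further
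  summands of~\(Y\).  For~\(A_{\le z}\), we take finite diagonal
  matrices whose entries are sums of idempotents~\(\mu\mu^*\), where
  \(\mu\) is~\(z\) or a path ending with the edge from~\(w\) to~\(z\).

  The homomorphism~\(\varphi\) maps \(I_H\) into~\(A_H\).  We claim
  that it induces isomorphisms
  \[
  h_*(I_H/I_G)\to h_*(A_H/A_G)
  \]
  for all hereditary sets \(G\subseteq H\).  By induction and the Five
  Lemma, we may assume that \(H\setminus G\) is a single vertex.  If
  this is~\(u_j\), then \(I_H/I_G\to A_H/A_G\) is an isomorphism
  by~\eqref{eq:quotients}.  If it is \(z\) or~\(w\), then this vertex
  is a full idempotent in both algebras.  The map between the corners
  is the identity on \(zBz\) or \(w(B/BzB)w\), respectively.  This
  proves the claim.

  The same holds for~\(\varphi'\).  Hence
  \((\varphi'_*)^{-1}\varphi_*\) is an isomorphism of filtered
  \(h\)-homology.  On~\(\K_0\), it maps the class of a vertex to the
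  class of the same vertex.  These classes generate the positive cones
  by \ref{L1} and~\ref{L2}, and their sum is the class of the unit.
\end{proof}

\subsection{What changes after completion?}
\label{sec:completion}

Now let \(k=\C\).  We use the same letters for the completions of our
modules to Hilbert \(\Cst(F)\)-modules.  For operators \(T_1\)
and~\(T_2\) on two Hilbert modules, we write \(T_1\sim T_2\) if
\(VT_1V^*-T_2\) is compact for some unitary~\(V\).  The next lemma is a
standard consequence of the absorption theorems of Voiculescu and
Kasparov.

\begin{lemma}
  \label{lem:absorb}
  Let \(N\) be a full, finitely generated projective Hilbert module
  over a unital \(\Cst\)-algebra.  Let \(S_N\) be the forward shift on
  \(\ell^2(\N)\otimes N\).  Then \(S_N\oplus W\sim S_N\) for each
  unitary~\(W\) on a countably generated Hilbert module.
\end{lemma}

\begin{proof}
  The module~\(N\) implements a Morita--Rieffel equivalence with the
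  unital \(\Cst\)-algebra \(D=\End(N)\).  So we may assume \(N=D\) and
  \(S_N=S\otimes1_D\).  Let \(U\) be the bilateral shift of infinite
  multiplicity on a separable Hilbert space~\(\mathcal H\).  It defines
  a faithful representation of \(\mathrm C(\T)\) whose image contains no
  non-zero compact operator.  Kasparov's
  theorem~\cite{Kasparov} for this representation gives
  \((U\otimes1_D)\oplus W_1\sim U\otimes1_D\) for every unitary~\(W_1\)
  on \(\mathcal H\otimes D\).  By his Stabilisation Theorem, we may take
  \(W_1=(U\otimes1_D)\oplus W\).  Since \(U\oplus U\) is unitarily
  equivalent to~\(U\), we get
  \((U\otimes1_D)\oplus W\sim U\otimes1_D\).  Voiculescu's
  theorem~\cite{Voiculescu} for the Toeplitz algebra gives
  \(S\sim S\oplus U\).  This relation survives tensoring with~\(1_D\)
  because \(D\) is unital.  Hence
  \[
  S_N\oplus W\sim S_N\oplus(U\otimes1_D)\oplus W
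  \sim S_N\oplus(U\otimes1_D)\sim S_N.\qedhere
  \]
\end{proof}

\begin{proposition}
  \label{pro:Cstar}
  If \(\lvert m_j\rvert=\lvert m'_j\rvert\) for all~\(j\), then
  \(\Cst(E(m))\cong\Cst(E(m'))\).
\end{proposition}

This also follows from the classification in~\cite{ERRS:Complete}.  We
give a direct proof because it shows where the algebraic and analytic
theories part.

\begin{proof}
  Again we only change the sign of~\(m_1\).  The representation of
  \(\Cst(E(m))\) on \(X=\Cst(E(m))p\) maps the ideal generated by~\(p\)
  isomorphically onto the compact operators.  The quotient by this
  ideal is \(\mathrm C(\T)^n\).  It acts faithfully modulo compact
  operators because each shift has essential spectrum~\(\T\).  So
  \(\Cst(E(m))\) is the \(\Cst\)-algebra generated by the compact
  operators on~\(X\) and the \(n\)~shifts, and similarly for~\(m'\).

  The modules \(N\) and~\(N'\) are full because they contain the
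  summand \(w\Cst(F)\).  Lemmas \ref{lem:shifts} and~\ref{lem:absorb}
  give
  \[
  S_N\sim S_N\oplus W\sim T,\qquad
  S_{N'}\sim S_{N'}\oplus W'\sim T^*.
  \]
  So there is a unitary~\(V\) such that \(VS_NV^*-S_{N'}^*\) is
  compact.  Conjugation by \(1_{X_0}\oplus V\) maps \(\Cst(E(m))\) onto
  \(\Cst(E(m'))\).
\end{proof}

This isomorphism induces \(x_1\mapsto x_1^{-1}\) on the quotient.  The
powers of the backward shift on the completed module tend to zero
pointwise, but they no longer kill each vector.  This is why the proof
of Proposition~\ref{pro:one_direction} does not apply to it.

\begin{corollary}
  \label{cor:many}
  For each \(n\ge1\), there are \(2^n\) essential finite graphs with
  \(n+2\) vertices and with the following properties.  Their
  \(\Cst\)-algebras are isomorphic.  Over every field, their Leavitt
  path algebras have isomorphic ordered, pointed, filtered algebraic
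  \(\K\)-theory, and no two of them are Morita equivalent.
\end{corollary}

\begin{proof}
  Take the graphs \(E(\pm1,\pm2,\dotsc,\pm n)\) and use Theorems
  \ref{the:distinct} and~\ref{the:homology} and
  Proposition~\ref{pro:Cstar}.
\end{proof}

\section{Comparison with earlier results}
\label{sec:earlier}

Several theorems separate Leavitt path algebras with the same
\(\K\)-theory by using extra structure.  Johansen and
S\o rensen~\cite{Johansen-Sorensen} show that the Cuntz splice may
change the \({}^*\)-isomorphism class over the ring~\(\Z\).  They
reduce this to the result of Matsumoto and
Matui~\cite{Matsumoto-Matui} on isomorphisms that preserve the
diagonal.  Bilich and Dor-On~\cite{Bilich-DorOn} show that graded
Morita equivalence amounts to strong shift equivalence of the
adjacency matrices, and so they disprove Hazrat's graded
classification conjecture.  These results do not restrict Morita
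equivalences that ignore the involution and the grading.  Hochschild
homology does restrict them, and Ara and
Corti\~nas~\cite{Ara-Cortinas} use it to separate tensor products of
Leavitt algebras.  By Theorem~\ref{the:homology}, it cannot separate
our examples.

Filtered algebraic \(\K\)-theory of Leavitt path algebras is studied
in \cite{Ruiz-Tomforde,AHL}, and its role in the classification
programme is surveyed in~\cite{Cortinas-Hazrat}.
Corollary~\ref{cor:many} shows that it is not a complete invariant for
finite graphs, even if all higher \(\K\)-groups are included.

The pair~\eqref{eq:pair} goes back to Eilers, Restorff, Ruiz and
S\o rensen~\cite{ERRS:Finite}.  They use such graphs to show that flow
equivalence and the Cuntz splice do not account for all stable
isomorphisms between \(\Cst\)-algebras of finite graphs.
In~\cite{ERRS:Complete}, they add one further move, called~(P), and
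prove that the enlarged list of moves generates stable isomorphism.
The next example shows that this move fails for Leavitt path algebras.

\begin{definition}
  Let \(v\) be a vertex whose strongly connected component contains at
  least two different cycles.  The \emph{Cuntz splice} at~\(v\) adds two
  vertices \(v_1\) and~\(v_2\), one loop at each of them, and one edge
  in each direction between \(v\) and~\(v_1\) and between \(v_1\)
  and~\(v_2\).
\end{definition}

\begin{example}
  Move~(P) at the vertex~\(u_1\) of \(E(-1)\) makes a Cuntz splice
  at~\(w\), with new vertices \(w_1\) and~\(w_2\), and then adds two
  edges from~\(u_1\) to~\(w_2\).  In the new graph, the group
  \(\coker d_{<u_1}\) is still \(\Z\cdot[z]\), with \([w_1]=0\) and
  \([w_2]=-[w]=[z]\).  The index of~\(\{u_1\}\) changes from~\(-[z]\)
  to \([w]+2[w_2]=[z]\).  As in the proof of
  Theorem~\ref{the:distinct}, the two Leavitt path algebras are not
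  Morita equivalent over any field.
\end{example}

\section{Flow equivalence up to Cuntz splices}
\label{sec:flow}

Flow equivalent essential graphs have equivalent
groupoids~\cite{CEOR} and hence Morita equivalent Leavitt path
algebras~\cite{Clark-Sims}; for simple algebras, this goes back
to~\cite{ALPS}.  We now prove the converse up to Cuntz splices.  For
\(k=\C\) and graphs that satisfy Condition~(H) of~\cite{ERRS:Finite},
this may be deduced from \cite{ERRS:Finite,ERRS:Complete} by passing
to \(\Cst\)-algebras.  In general, that passage forgets too much, by
Proposition~\ref{pro:Cstar}.

\subsection{Boundary maps}
\label{sec:boundary}

We return to the setting of Section~\ref{sec:Morita}.  So \(\Phi\) is a
Morita equivalence between the Leavitt path algebras of two looped
graphs \(E\) and~\(E'\).

\begin{lemma}
  \label{lem:tau}
  For each \(i\in\mathcal P\), there is an isomorphism
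  \(\tau_i\colon\ker d_i\to\ker d'_i\) with
  \(\kappa_{<i}\delta_i=\delta'_i\tau_i\).  If \(i\) is cyclic with
  vertices \(v\) and~\(v'\), then we may take \(\tau_i(v)=v'\).
\end{lemma}

\begin{proof}
  The cyclic case is Theorem~\ref{the:index}.  Let \(i\) be
  non-cyclic.  Let \(G_i\) be the quotient of \(\K_1(L(E_i))\) by the
  classes of scalar automorphisms of finitely generated projective
  modules.  The scalars form the centre by~\ref{L3}.  So \(\Phi_i\)
  induces an isomorphism \(\Phi_{i*}\colon G_i\to G'_i\).  By \ref{L1}
  and~\ref{L4}, \(G_i\) is a free Abelian group of the same rank as
  \(\ker d_i\).

  The extension in~\ref{L5} for the graph~\(E_i\) has an index map with
  values in the free Abelian group on the classes~\([q_v]\).  It
  vanishes on scalar automorphisms because these lift to automorphisms
  by~\ref{L1}.  So we get a map \(\rho\colon G_i\to\Z^{E_i^0}\).  If
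  \(\xi\in\ker d_i\), then \(\sum\xi_v[q_v]\) vanishes in \(\K_0\) of
  the Cohn algebra.  By exactness, the image of~\(\rho\) contains
  \(\ker d_i\).  This subgroup is a direct summand of~\(\Z^{E_i^0}\) and
  has the same rank as~\(G_i\).  Hence \(\rho\) is an isomorphism
  \(G_i\to\ker d_i\).

  The Cohn algebra of~\(E_i\) maps to \(L(E_{\le i})\) by sending each
  generator to the generator of the same name.  This maps~\(q_v\) to the
  sum of the idempotents~\(ee^*\) for the edges~\(e\) that start
  at~\(v\) and leave the component.  So it is a morphism of extensions
  over the identity map of \(L(E_i)\).  The naturality of the index map
  gives \(\partial=-\delta_i\rho\) on~\(G_i\).  The same holds
  for~\(E'\), and \(\kappa_{<i}\partial=\partial\Phi_{i*}\).  Thus
  \(\tau_i=\rho'\Phi_{i*}\rho^{-1}\) has the required property.
\end{proof}

\subsection{Equivalence of block matrices}
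\label{sec:blocks}

A \emph{filtered group} is a direct sum
\(C=\bigoplus_{i\in\mathcal P}C_i\) of free Abelian groups with given
finite bases.  Let \(C_H=\bigoplus_{i\in H}C_i\).  A homomorphism
\(f\colon C\to C'\) is \emph{filtered} if
\(f(C_i)\subseteq C'_{\le i}\) for all~\(i\).  Then it has diagonal
blocks \(f_i\colon C_i\to C'_i\), and it has a filtered inverse if all
of these are invertible.  Our main example is the map~\(d\)
on~\(\Z^{E^0}\).

A \emph{stabilisation} of a filtered endomorphism~\(d\) is its direct
sum with the identity map on a filtered group.  Stabilising changes
neither the groups \(\coker d_H\) and \(\ker d_i\) nor the
maps~\(\delta_i\).  An \emph{equivalence} from~\(d\) to~\(d'\) is a
pair of filtered isomorphisms \(U,V\colon C\to C'\) with \(Ud=d'V\).
Its \emph{sign at~\(i\)} is \(\det U_i\cdot\det V_i\); this does not
depend on how we order the bases.

Consider an equivalence between stabilisations of the maps \(d\)
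and~\(d'\) for two looped graphs with the same poset of components and
the same cyclic components.  It is \emph{positive on cycles} if, for
each cyclic~\(i\), the isomorphisms \(\coker d_i\to\coker d'_i\) and
\(\ker d_i\to\ker d'_i\) induced by \(U_i\) and~\(V_i\) map the vertex
to the vertex.  We need the following part of Boyle's classification
of reducible shifts of finite type.

\begin{theorem}[{\cite[Theorem~3.1]{Boyle}}]
  \label{the:Boyle}
  Two such graphs are flow equivalent if there is an equivalence
  \((U,V)\) between stabilisations of \(d\) and~\(d'\) that is positive
  on cycles and has \(\det U_i=\det V_i=1\) for all~\(i\).
\end{theorem}

The next lemma is a stable form of a lifting theorem by Boyle and
Huang~\cite{Boyle-Huang}.  We prove it because we must control the
maps on the cyclic components.

\begin{lemma}
  \label{lem:lift}
  Let \(E\) and~\(E'\) be looped graphs with Morita equivalent Leavitt
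  path algebras.  Then there is an equivalence between stabilisations
  of \(d\) and~\(d'\) that is positive on cycles.  Its sign at each
  cyclic component is~\(+1\).
\end{lemma}

\begin{proof}
  Let \(C=\Z^{E^0}\) and \(C'=\Z^{E'^0}\).  For a vertex~\(v\) in the
  component~\(i\), choose \(f(v)\in C'_{\le i}\) representing
  \(\kappa_{\le i}[v]\).  This defines a filtered map
  \(f\colon C\to C'\) that induces~\(\kappa_H\) for each
  hereditary~\(H\).  Choose \(g\colon C'\to C\) for the
  maps~\(\kappa_H^{-1}\) in the same way.  Define
  \[
  U=\begin{pmatrix}1&0\\f&1\end{pmatrix}
  \begin{pmatrix}1&-g\\0&1\end{pmatrix}
  =\begin{pmatrix}1&-g\\f&1-fg\end{pmatrix}
  \qquad\text{on }\tilde C=C\oplus C'.
  \]
  This is a filtered automorphism.  If \((a,b)\in\tilde C_H\), then the
  second entry of \(U(a,b)\) has the class \(\kappa_H[a]\) in
  \(\coker d'_H\).  So \(U\) induces the isomorphisms~\(\kappa_H\)
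  between the cokernels for the stabilisations \(d\oplus1\) and
  \(1\oplus d'\).  Hence the maps \(D=U\circ(d\oplus1)\) and
  \(D'=1\oplus d'\) satisfy
  \begin{equation}
    \label{eq:images}
    D(\tilde C_H)=D'(\tilde C_H)\qquad\text{for all hereditary }H.
  \end{equation}
  In particular, \(D_i\) and~\(D'_i\) have the same image.  Their
  kernels are \(\ker d_i\) and \(\ker d'_i\).

  We construct a filtered map~\(V\) with \(D'V=D\).  Since the image
  of~\(D_i\) is free, a basis of \(\ker d_i\) extends to a basis
  of~\(\tilde C_i\).  Let \(\xi\) be one of these basis vectors.  If
  \(\xi\notin\ker d_i\), we use~\eqref{eq:images} to choose
  \(V\xi\in\tilde C_{\le i}\) with \(D'V\xi=D\xi\).  If
  \(\xi\in\ker d_i\), then \(D\xi\) and \(D'\tau_i\xi\) belong
  to~\(\tilde C_{<i}\).  Their classes in \(\coker d'_{<i}\) are
  \(\kappa_{<i}\delta_i\xi\) and \(\delta'_i\tau_i\xi\), which are equal
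  by Lemma~\ref{lem:tau}.  So there is \(\eta\in\tilde C_{<i}\) with
  \(D\xi=D'(\tau_i\xi+\eta)\), and we let \(V\xi=\tau_i\xi+\eta\).

  The block~\(V_i\) restricts to the isomorphism~\(\tau_i\) between the
  kernels of \(D_i\) and~\(D'_i\), and it induces the identity map on
  their common image.  So it is invertible.  Thus \((U,V)\) is an
  equivalence.  It induces the maps \(\kappa_i\) and~\(\tau_i\).  Hence
  it is positive on cycles by Theorem~\ref{the:index} and
  Lemma~\ref{lem:tau}.

  Let \(i\) be cyclic.  Order the bases so that the \(i\)th blocks of
  both stabilisations have the form \(0\oplus1\).  Then \(U_i\)
  and~\(V_i\) are triangular with the same lower right entry.  Their
  upper left entries are~\(1\) by positivity.  So
  \(\det U_i=\det V_i\).
\end{proof}

It is well known that the Cuntz splice changes a sign.  We record this
in the form that we need.

\begin{lemma}
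  \label{lem:splice}
  Let \(E^-\) be the Cuntz splice of a looped graph~\(E\) at a
  vertex~\(v\) in a non-cyclic component~\(i\).  There is an
  equivalence from a stabilisation of~\(d\) to the map~\(d^-\)
  for~\(E^-\) that has sign~\(-1\) at~\(i\) and whose other diagonal
  blocks are identity maps.
\end{lemma}

\begin{proof}
  The graph~\(E^-\) is looped and has the same poset of components.  We
  have
  \[
  d^-(v)=d(v)-v_1,\qquad d^-(v_1)=-v-v_2,\qquad d^-(v_2)=-v_1,
  \]
  and \(d^-=d\) on the remaining vertices.  Let \(V(v)=v-v_2\),
  \(U(v_1)=-v-v_2\) and \(U(v_2)=-v_1\), and let \(U\) and~\(V\) fix all
  other vertices.  Then \(U\circ(d\oplus1)=d^-V\), \(\det V_i=1\) and
  \(\det U_i=-1\).
\end{proof}

\begin{theorem}
  \label{the:flow}
  Let \(E\) and~\(E'\) be essential finite graphs whose Leavitt path
  algebras over some field are Morita equivalent.  Then \(E'\) is
  obtained from~\(E\) by flow equivalences and Cuntz splices.  If \(E\)
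  is looped, then \(E'\) is flow equivalent to a graph obtained
  from~\(E\) by at most one Cuntz splice in each non-cyclic component.
\end{theorem}

\begin{proof}
  After collapsing vertices, we may assume that both graphs are looped.
  Take the equivalence in Lemma~\ref{lem:lift}.  The components where
  its sign is~\(-1\) are not cyclic.  Make one Cuntz splice in each of
  these components of~\(E\), and call the result~\(E''\).  After further
  stabilisation, we may compose with the inverses of the equivalences
  in Lemma~\ref{lem:splice}.  This gives an equivalence \((U,V)\)
  between stabilisations of \(d''\) and~\(d'\) that is positive on
  cycles and has \(\det U_i=\det V_i\) for all~\(i\).  If this
  determinant is~\(-1\), we add one more basis vector to the \(i\)th
  block of both stabilisations and let \(U\) and~\(V\) act on it
  by~\(-1\).  This does not change the induced maps on kernels and
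  cokernels.  Now all determinants are~\(1\).  So \(E''\) and~\(E'\) are
  flow equivalent by Theorem~\ref{the:Boyle}.
\end{proof}

\begin{corollary}
  Let \(E\) be a looped graph with \(t\)~non-cyclic components.  The
  essential finite graphs whose Leavitt path algebras are Morita
  equivalent to \(L(E)\) lie in at most \(2^t\) flow equivalence
  classes.
\end{corollary}

\begin{proof}
  The vertex for the Cuntz splice in each component may be fixed in
  advance in the proof of Theorem~\ref{the:flow}.
\end{proof}

Thus Morita equivalence of Leavitt path algebras of essential finite
graphs lies between flow equivalence and flow equivalence up to Cuntz
splices.  It is strictly finer than stable isomorphism of the graph
\(\Cst\)-algebras, whichever way the question about the Cuntz splice is
answered.

\end{document}
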